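\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}
\def\OO{\mathcal O}\def\BB{\mathcal B}
\def\w{{\textstyle\bigwedge}}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[The Matsusaka--Ran inequality in every dimension]{The Matsusaka--Ran Inequality in Every Dimension, and Cycles of Minimal Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the least degree of a nondegenerate cycle of any dimension on a polarized complex abelian variety of dimension $g$. There are three results.

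1. A nondegenerate $d$-cycle has degree at least $g!/(g-d)!$. Equality holds exactly for cycles of minimal class with respect to a principal polarization. For curves this is due to Ran.

2. Nondegenerate cycles whose codimensions $c_1,\dots,c_m$ add up to $g$ have intersection number at least $g!/(c_1!\cdots c_m!)$. For $m\ge3$, equality again characterizes minimal classes.

3. Every effective cycle of minimal class is reduced. It is irreducible if the polarization is indecomposable and no simple isogeny factor is repeated.

The main tool is an algebraic integer attached to a cycle, whose conjugates are computed on the conjugate abelian varieties.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper, we extend the numerical part of the Matsusaka--Ran criterion from curves to cycles of arbitrary dimension. We obtain the sharp lower bound for the degree of a nondegenerate cycle, determine the cohomology classes that attain it, and study the components of the extremal cycles.

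Throughout, $A$ is a complex abelian variety of dimension $g\ge2$. Cycles have pure dimension $d$ and codimension $c=g-d$, with $0<d<g$. For an ample class $L$ we write $\chi(L)=L^g/g!$.

\subsection*{Cycles of minimal degree}
Following Ran \cite{Ran}, an effective $d$-cycle $Z$ is \emph{nondegenerate} if no nonzero holomorphic $d$-form on $A$ restricts to zero on the smooth locus of every component of $Z$. A curve is nondegenerate when it generates $A$, and a divisor when it is ample. If $\theta$ is a principal polarization, the class $\theta^c/c!$ is called \emph{minimal}. Effective cycles of minimal class are nondegenerate. The basic examples are the loci $W_d$ in a Jacobian.

The criterion of Matsusaka and Ran \cite{Matsusaka, Ran}, see also \cite[Section 11.8]{BL}, says that a nondegenerate $1$-cycle $Z$ satisfies $Z\cdot L\ge g$ for every ample $L$. In case of equality, $L$ is principal, $Z$ is reduced, and $(A,L)$ is the product of the Jacobians of the components of $Z$.

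In higher dimension, Ran proved that nondegenerate subvarieties of complementary dimensions satisfy
\begin{equation}\label{eq:Ran}
X\cdot Y\ge\binom gd .
\end{equation}
Applied to a complete intersection $Y$, this gives the bound $\binom gd$ for the degree of $X$. The degree of $W_d$ is $d!$ times as large. Our first result closes this gap.

\begin{Thm}\label{thm:degree}
Let $L$ be an ample class on $A$, and let $Z$ be a nondegenerate effective $d$-cycle. Then
\[
Z\cdot L^d\ \ge\ \frac{g!}{(g-d)!}\,\chi(L)^{d/g}.
\]
Equality holds if and only if $L$ is a multiple of a principal polarization $\theta$ and $[Z]=\theta^c/c!$.
\end{Thm}

No assumption is made on the Hodge classes or the endomorphisms of $A$. In particular, the single inequality $Z\cdot L^d\le g!/(g-d)!$ forces $L$ to be principal and determines the class of $Z$.

\subsection*{Intersections and sums}
The same method extends \eqref{eq:Ran} to any number of cycles.

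\begin{Thm}\label{thm:multi}
Let $Z_1,\dots,Z_m$ be nondegenerate effective cycles on $A$, of dimensions $d_i$ and codimensions $c_i$.
\begin{itemize}
\item[(a)] If $\sum c_i=g$, then $Z_1\cdots Z_m\ge g!/(c_1!\cdots c_m!)$.
\item[(b)] If $\sum d_i=g$, then the addition map $Z_1\times\dots\times Z_m\to A$ has degree at least $g!/(d_1!\cdots d_m!)$.
\end{itemize}
If $m\ge3$, then in either case equality holds if and only if there is a principal polarization $\theta$ on $A$ with $[Z_i]=\theta^{c_i}/c_i!$ for all $i$.
\end{Thm}

For example, three nondegenerate fourfolds in an abelian sixfold have intersection number at least $90$, whereas the constant in \eqref{eq:Ran} is $15$. The polarization $\theta$ is not part of the data: it is produced by the equality.

\subsection*{Cycles of minimal class}
Debarre \cite{Debarre} conjectured that for $1<c<g$, an indecomposable principally polarized abelian variety carries an effective cycle of minimal class only if it is a Jacobian or the intermediate Jacobian of a cubic threefold. In these examples the known cycles are irreducible subvarieties. For curves and for divisors, it is classical that a cycle of minimal class can be reducible only when the polarization decomposes.

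We say that $A$ has \emph{no repeated factor} if it is isogenous to a product of pairwise non-isogenous simple abelian varieties.

\begin{Thm}\label{thm:components}
Let $(A,\theta)$ be principally polarized, and let $Z$ be an effective cycle of minimal class.
\begin{itemize}
\item[(a)] The cycle $Z$ is reduced.
\item[(b)] Assume that $A$ has no repeated factor, and let $(A,\theta)=\prod_j(A_j,\theta_j)$ be its decomposition into indecomposable factors. Then the class of each component of $Z$ is a sum of distinct monomials $\prod_j\theta_j^{b_j}/b_j!$. In particular, if $(A,\theta)$ is indecomposable, then $Z$ is irreducible.
\end{itemize}
\end{Thm}

\subsection*{Approach}
\subsubsection*{The determinant of a cycle}
The class of an effective $d$-cycle is a semipositive Hermitian form on $H^{d,0}(A)$. We normalize its determinant by the volume of $A$. A convexity inequality bounds intersection numbers from below by these determinants.

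\subsubsection*{Conjugate varieties}
For a divisor the determinant is an Euler characteristic, hence an integer. In general we show that it is an algebraic integer, and that its conjugates are the determinants of the conjugate cycles. They are therefore positive when the cycle is nondegenerate, and their product is at least one. Intersection numbers do not change under conjugation, and the inequalities follow.

\subsubsection*{Components}
A similar argument shows that the components of a cycle of minimal class define complementary orthogonal projectors. The Ax--Schanuel theorem explains this orthogonality by abelian subvarieties. A local argument at each prime then shows that these subvarieties split off as principally polarized factors.

\subsection*{Applications}
Theorem \ref{thm:multi} gives a characterization of Jacobians in which no polarization is assumed.

\begin{Cor}
Let $Z_1,\dots,Z_m$, $m\ge3$, be nondegenerate effective cycles whose dimensions add up to $g$, with $Z_1$ an irreducible curve. If the addition map has degree at most $g!/(d_1!\cdots d_m!)$, then $A$ is the Jacobian of $Z_1$, and each $Z_i$ is a translate of $\pm W_{d_i}$.
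\end{Cor}
\begin{proof}
By Theorem \ref{thm:multi}, all $Z_i$ have minimal class for one principal polarization. Apply the Matsusaka--Ran criterion to $Z_1$. Then apply Debarre's theorem \cite{Debarre} that an effective cycle of minimal class on a Jacobian is a translate of $\pm W_d$.
\end{proof}

Without nondegeneracy we still obtain the following bound, proved in Section \ref{sec:components}.

\begin{Cor}\label{cor:simple}
Every $d$-dimensional subvariety $X$ of a simple principally polarized abelian variety satisfies $X\cdot\theta^d\ge d!\,\bigl(d(g-d)+1\bigr)$.
\end{Cor}

\subsection*{Open questions}
\subsubsection*{Classification}
Our results determine the minimal degree and the extremal classes. They do not prove Debarre's conjecture. When $A$ has no repeated factor, Theorem \ref{thm:components} reduces that conjecture from cycles to subvarieties.

\subsubsection*{Repeated factors}
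We have not been able to remove the hypothesis on $A$ from Theorem \ref{thm:components}(b). It is used only to ensure that the tangent spaces of all abelian subvarieties are compatible with one orthogonal decomposition.

\subsection*{Related work}
The closest earlier results are Ran's inequality \eqref{eq:Ran}, which is the case $m=2$ of Theorem \ref{thm:multi}, and the case of curves in Theorem \ref{thm:degree}, see \cite{Ran, Debarre:curves}. The description of cycle classes by Hermitian forms is used in \cite{Ran, DELV}.

Subvarieties of minimal class are classified on fourfolds in \cite{Ran} and on Jacobians in \cite{Debarre}. Pareschi and Popa \cite{PP} related them to generic vanishing; for later work in that direction see \cite{CMPS, Chen, MP}.

The comparison of cycle classes on conjugate varieties is the one underlying Deligne's absolute Hodge classes \cite{Deligne}. Bounding the trace of a totally positive algebraic integer by means of its norm is a classical device. The inequality in Appendix \ref{app} is an instance of the Kempf--Ness minimality principle \cite{KN}. Lemma \ref{lem:CdF} is a theorem of Castelnuovo--de Franchis type, in the tradition of \cite{Ran, Catanese}; we derive the form we need from Ax's theorem \cite{Ax}.

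\subsection*{Plan of the paper}
Section \ref{sec:review} attaches matrices to cycles, and Section \ref{sec:arith} establishes their arithmetic properties. Theorems \ref{thm:degree} and \ref{thm:multi} are proved in Section \ref{sec:ineq}, using the linear algebra of Appendix \ref{app}. Theorem \ref{thm:components} is proved in Sections \ref{sec:components} and \ref{sec:lattice}.

\section{Review: cycle classes as matrices}\label{sec:review}

In this section, we write cycle classes as matrices in a way that uses only the Hodge filtration and the class of a point.

Let $V=T_0A$, $H=H^1(A,\C)$ and $W=H^{1,0}(A)=V^*$. We identify $H^n(A,\C)$ with $\w^nH$, so that $F^pH^n(A,\C)=\w^pW\wedge\w^{n-p}H$. For subsets $I_1,\dots,I_m$ of $\{1,\dots,g\}$, each listed in increasing order, let $\eps(I_1,\dots,I_m)$ be the sign of the permutation that sorts their concatenation. We set it equal to zero if two of the subsets meet.

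\begin{Def}
A basis $e_1,\dots,e_g,f_1,\dots,f_g$ of $H$ is \emph{adapted} if the $e_j$ span $W$ and $\prod_j(e_j\wedge f_j)$ is the class of a point.
\end{Def}

For $I=\{i_1<\dots<i_c\}$ and $J=\{j_1<\dots<j_c\}$ put $m_{IJ}=\prod_s(e_{i_s}\wedge f_{j_s})$. Then
\begin{equation}\label{eq:mult}
m_{IJ}\wedge m_{I'J'}=\eps(I,I')\,\eps(J,J')\,m_{I\cup I',J\cup J'}.
\end{equation}
A class $\alpha\in F^cH^{2c}(A,\C)$ has a unique expansion
\[
\alpha\equiv\sum_{I,J}b_{IJ}\,m_{IJ}\pmod{F^{c+1}}.
\]
We set
\[
B(\alpha)=(b_{IJ}),\qquad C(\alpha)=\Bigl(\int_A\alpha\wedge m_{KK'}\Bigr)_{|K|=|K'|=d},\qquad \Delta(\alpha)=\det B(\alpha).
\]
Both matrices have size $\binom gc$. By \eqref{eq:mult} they are conjugate by a signed permutation matrix. For a class $\eta$ of type $(1,1)$ we have $B(\eta^c/c!)=\w^cB(\eta)$.

A change of adapted basis replaces $B(\alpha)$ by $\w^cG\cdot B(\alpha)\cdot\w^cG'$, where $G,G'\in\GL_g(\C)$ do not depend on $\alpha$ and $\det G\det G'=1$. Hence $\Delta(\alpha)$ is independent of the adapted basis.

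\subsection*{Positivity}
Linear coordinates $z_1,\dots,z_g$ on $V$ are \emph{unimodular} if $e_j=dz_j$, $f_j=i\,d\bar z_j$ is an adapted basis. We then give $V$ the Hermitian metric for which the coordinates are orthonormal, and we put $\eta_0=\sum e_j\wedge f_j$. For an ample class $L$, there are unimodular coordinates with $L=\chi(L)^{1/g}\eta_0$.

Let $X\subset A$ be an irreducible subvariety of dimension $d$. For a smooth point $x$, let $\xi_x\in\w^dV$ be a unit vector spanning $\w^dT_xX$. In unimodular coordinates,
\begin{equation}\label{eq:average}
C(X)=\int_X\xi_x\xi_x^*\ \frac{\eta_0^d}{d!}.
\end{equation}
Thus $C(X)$ is a semipositive Hermitian operator on $\w^dV$, and its image is
\[
U(X)=\text{the span of the vectors }\xi_x .
\]
For an effective cycle $Z$, it follows that $B(Z)$ and $C(Z)$ are semipositive. Moreover $\Delta(Z)\ge0$, with $\Delta(Z)>0$ if and only if $Z$ is nondegenerate. We put
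\[
\delta(Z)=\Delta(Z)^{1/\binom gc}.
\]

\section{Integrality and conjugate varieties}\label{sec:arith}

The goal of this section is to control $\Delta(Z)$ arithmetically. For $\sigma\in\Aut(\C)$, let $A^\sigma$ and $Z^\sigma$ be obtained by base change along $\sigma$. This operation preserves effectivity, ampleness, intersection numbers and degrees of maps.

If $\theta$ is a principal polarization, let $p_Z$ be the characteristic polynomial of $B(\theta^c/c!)^{-1}B(Z)$. It does not depend on the adapted basis. In unimodular coordinates with $\theta=\eta_0$, it is the characteristic polynomial of $C(Z)$.

\begin{Prop}\label{prop:arith}
Let $Z$ be an effective cycle and $\sigma\in\Aut(\C)$.
\begin{itemize}
\item[(a)] The number $\Delta(Z)$ is an algebraic integer, and $\Delta(Z^\sigma)=\sigma(\Delta(Z))$.
\item[(b)] If $\theta$ is a principal polarization, then the roots of $p_Z$ are algebraic integers, and $p_{Z^\sigma}=\sigma(p_Z)$, where $A^\sigma$ is polarized by $\theta^\sigma$.
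\end{itemize}
\end{Prop}

\begin{proof}
The ring of algebraic integers is the intersection of the valuation rings with fraction field $\C$. Let $R$ be such a ring, and let $H_R=H^1(A,\Z)\otimes R\subset H$. The module $H_R/(W\cap H_R)$ is finitely generated and torsion-free, hence free. So $H_R$ has a basis $e_1,\dots,e_g,f_1,\dots,f_g$ with the $e_j$ spanning $W$. The product $\prod(e_j\wedge f_j)$ is a unit of $R$ times the class of a point. After rescaling $f_1$, the basis is adapted.

The class of $Z$ lies in $\w^{2c}H_R$. In this basis $B(Z)$ therefore has entries in $R$, and $\Delta(Z)\in R$. If $\theta$ is principal, the matrix $B(\theta^c/c!)$ also has entries in $R$. Its determinant is $1$, as one sees in coordinates with $\theta=\eta_0$. Hence $p_Z$ is a monic polynomial with coefficients in $R$. This proves both integrality statements.

Now identify $H^*(A,\C)$ with algebraic de Rham cohomology. The de Rham class of a cycle of codimension $c$ is $(2\pi i)^c$ times its Betti class. Replacing each $f_j$ by $2\pi i f_j$ turns an adapted basis into one adapted to the de Rham class of a point. The matrix of the de Rham class of $Z$ in the new basis is again $B(Z)$.

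Base change gives a $\sigma$-linear ring isomorphism $H^*_{\mathrm{dR}}(A)\to H^*_{\mathrm{dR}}(A^\sigma)$ that respects Hodge filtrations and de Rham cycle classes \cite[Sections 1 and 2]{Deligne}. It carries our basis to an adapted basis for $A^\sigma$, in which $B(Z^\sigma)=\sigma(B(Z))$. The same applies to the powers of $\theta$. The remaining assertions follow.
\end{proof}

In particular, the conjugates of a nondegenerate cycle are nondegenerate.

\begin{Cor}\label{cor:norm}
Let $Z_1,\dots,Z_m$ be nondegenerate effective cycles. If $\prod_i\delta(Z_i^\sigma)\le1$ for all $\sigma\in\Aut(\C)$, then $\prod_i\delta(Z_i)=1$.
\end{Cor}

\begin{proof}
Let $E\subset\C$ be a number field containing all $\Delta(Z_i)$. Extend each embedding of $E$ into $\C$ to an automorphism of $\C$, extending the inclusion by the identity. For each $i$, the product of the positive numbers $\Delta(Z_i^\sigma)$ over these automorphisms is the norm of an algebraic integer, so it is at least $1$. Hence the numbers $\prod_i\delta(Z_i^\sigma)$ have product at least $1$. Each is at most $1$, so each equals $1$.
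\end{proof}

\section{The inequalities}\label{sec:ineq}

In this section we prove Theorems \ref{thm:degree} and \ref{thm:multi}. We begin with the lemma that produces the principal polarization in the case of equality.

\begin{Lem}\label{lem:scalar}
Let $Z\neq0$ be an effective cycle such that $B(Z)$ is a scalar matrix in some unimodular coordinates. Then $\eta_0$ is a positive multiple of a primitive integral ample class $\theta$, and $\delta(Z)\ge1$. If $\delta(Z)=1$, then $\theta$ is principal and $[Z]=\theta^c/c!$.
\end{Lem}

\begin{proof}
The class $[Z]$ is a positive multiple of $\eta_0^c$. Its annihilator in $\mathfrak{sl}(H)$ contains $\mathfrak{sp}(\eta_0)$, and it is a proper subalgebra because $0<c<g$. Since $\mathfrak{sl}(H)/\mathfrak{sp}(\eta_0)$ is an irreducible $\mathfrak{sp}(\eta_0)$-module, the annihilator equals $\mathfrak{sp}(\eta_0)$. This subalgebra is therefore defined over $\Q$. So is its line of invariants $\C\eta_0\subset\w^2H$, which gives $\theta$.

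Let $(n_1,\dots,n_g)$ be the type of $\theta$, with $1=n_1\mid n_2\mid\dots\mid n_g$, and write $[Z]=s\,\theta^c/c!$. In a symplectic basis of $H^1(A,\Z)$, one coefficient of $[Z]$ is $s\,n_1\cdots n_c$. This is a positive integer, so
\[
\delta(Z)=s\,(n_1\cdots n_g)^{c/g}\ \ge\ s\,n_1\cdots n_c\ \ge\ 1.
\]
Equality in the first step forces all $n_j$ to be equal, hence equal to $1$. Equality in the second then gives $s=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degree}]
Choose unimodular coordinates with $L=\chi(L)^{1/g}\eta_0$. The inequality of arithmetic and geometric means gives
\begin{equation}\label{eq:AMGM}
Z\cdot L^d=d!\,\chi(L)^{d/g}\tr C(Z)\ \ge\ \frac{g!}{c!}\,\chi(L)^{d/g}\,\delta(Z),
\end{equation}
with equality if and only if $C(Z)$ is scalar.

Suppose that $Z\cdot L^d\le\frac{g!}{c!}\chi(L)^{d/g}$. Applying \eqref{eq:AMGM} on each $A^\sigma$, we get $\delta(Z^\sigma)\le1$ for all $\sigma$. By Corollary \ref{cor:norm}, $\delta(Z)=1$. So $Z\cdot L^d$ equals the asserted bound, and $C(Z)$ is scalar. Lemma \ref{lem:scalar} now shows that $L$ is a multiple of a principal polarization for which $Z$ has minimal class. Conversely, such a pair $(L,Z)$ attains the bound.
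\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:multi}]
Choose unimodular coordinates. In case (a), put $k_i=c_i$ and $M_i=B(Z_i)$, and let $N$ be the intersection number. In case (b), put $k_i=d_i$ and $M_i=C(Z_i)$, and let $N$ be the degree of the addition map. In both cases
\[
N=\sum\eps(I_1,\dots,I_m)\,\eps(J_1,\dots,J_m)\prod_i(M_i)_{I_iJ_i},
\]
where $|I_i|=|J_i|=k_i$. In case (a) this follows from \eqref{eq:mult}. In case (b), pull back the class of a point by the addition map, which sends each $e_j$ and $f_j$ to the sum of its pullbacks from the $m$ factors, and integrate over $\prod Z_i$.

Let $\mu=g!/\prod k_i!$. Proposition \ref{prop:mixed} gives
\begin{equation}\label{eq:mixed}
N\ge\mu\prod_i\delta(Z_i),
\end{equation}
and the same holds on every conjugate of $A$. Suppose that $N\le\mu$. Then Corollary \ref{cor:norm} gives $\prod\delta(Z_i)=1$. Hence $N=\mu$, and \eqref{eq:mixed} is an equality.

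If $m\ge3$, Proposition \ref{prop:mixed} provides a positive definite Hermitian matrix $G$ such that each $M_i$ is a multiple of $\w^{k_i}G$. After a change of unimodular coordinates, all $M_i$ are scalar. Lemma \ref{lem:scalar} applies to each $Z_i$, with the same class $\theta$, and gives $\delta(Z_i)\ge1$. So $\delta(Z_i)=1$ for all $i$, the class $\theta$ is principal, and each $Z_i$ has minimal class. Conversely, minimal classes have $M_i=\mathrm{id}$ in suitable coordinates, and then $N=\mu$.
\end{proof}

\section{The components of a cycle of minimal class}\label{sec:components}

In this section we prove Theorem \ref{thm:components}(a) and compute the classes of the components. We fix a principal polarization $\theta$ and unimodular coordinates with $\theta=\eta_0$.

\begin{Prop}\label{prop:projectors}
Let $Z=\sum n_iX_i$ be an effective cycle of minimal class, with distinct irreducible components $X_i$. Then all $n_i=1$, the operator $C(X_i)$ is the orthogonal projector onto $U(X_i)$, and $\w^dV$ is the orthogonal direct sum of the $U(X_i)$.
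\end{Prop}

\begin{proof}
We have $\sum n_iC(X_i)=\mathrm{id}$, so the eigenvalues of $C(X_i)$ lie in $[0,1/n_i]$. The same holds for $X_i^\sigma$, since $Z^\sigma$ also has minimal class.

Let $\lambda$ be a nonzero eigenvalue of $C(X_i)$; one exists by \eqref{eq:average}. By Proposition \ref{prop:arith}(b), $\lambda$ is an algebraic integer whose conjugates all lie in $(0,1/n_i]$. Its norm is a positive integer, so $n_i=1$ and $\lambda=1$. Thus the $C(X_i)$ are orthogonal projectors. Their sum is the identity, so their images are mutually orthogonal and span $\w^dV$.
\end{proof}

\subsection*{Decomposable forms}
A tangent space of one component now gives a decomposable $d$-form that vanishes on every other component. To use this we need the following theorem.

\begin{Thm}[Ax \cite{Ax}]\label{thm:Ax}
Let $\Phi\subset V$ be a connected, locally closed complex submanifold. Let $M\subset A$ be the smallest abelian subvariety that has a translate containing $\exp\Phi$. Then the Zariski closure of $\{(v,\exp v):v\in\Phi\}$ in $V\times A$ has dimension at least $\dim\Phi+\dim M$.
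\end{Thm}

\begin{Lem}\label{lem:CdF}
Let $X\subset A$ be irreducible of dimension $d$. Let $S\subset W$ be a subspace of dimension $d$ such that $\w^dS$ restricts to zero on $X$. Then there is a quotient $\pi\colon A\to A/M$ by an abelian subvariety such that
\[
\dim\bigl(S\cap\pi^*H^{1,0}(A/M)\bigr)>\dim\pi(X).
\]
\end{Lem}

\begin{proof}
Let $K\subset V$ be the common kernel of the forms in $S$. At every smooth point $x$, the map $T_xX\to V/K$ has rank less than $d$. There are only countably many abelian subvarieties of $A$. We may therefore choose $x$ so that this rank is maximal at $x$, and so that for every quotient $\pi$ the fibre of $\pi|_X$ has dimension $d-\dim\pi(X)$ at $x$.

Let $v\in V$ be a lift of $x$. By the constant rank theorem, there is a connected submanifold $\Phi\subset v+K$ of positive dimension through $v$ with $\exp\Phi\subset X$. Let $M$ be as in Theorem \ref{thm:Ax}, with tangent space $V_M$ and quotient map $\pi$. Then $\Phi\subset v+(K\cap V_M)$, and $\exp\Phi$ lies in a component through $x$ of a fibre of $\pi|_X$. Hence
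\[
\dim(K\cap V_M)+d-\dim\pi(X)\ \ge\ 1+\dim M .
\]
The space $S\cap\pi^*H^{1,0}(A/M)$ is the annihilator of $K+V_M$. Its dimension is $d-\dim M+\dim(K\cap V_M)$, which is therefore greater than $\dim\pi(X)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:simple}]
We may assume that $X$ is irreducible. Let $r=\dim U(X)$. The conclusion of Lemma \ref{lem:CdF} fails for $M=0$ and for $M=A$, so no nonzero decomposable $d$-form vanishes on $X$. The forms vanishing on $X$ thus define a linear subspace of codimension $r$ in $\mathbb P(\w^dW)$ that misses the Grassmannian. This gives $r\ge d(g-d)+1$.

By Proposition \ref{prop:arith}(b), every $C(X^\sigma)$ has rank $r$, and the products of their nonzero eigenvalues run through the conjugates of a nonzero algebraic integer. For some $\sigma$ this product is at least $1$. Then $X\cdot\theta^d=d!\tr C(X^\sigma)\ge d!\,r$.
\end{proof}

\subsection*{The class of a component}
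Assume now that $A$ has no repeated factor. It has finitely many simple abelian subvarieties $N_1,\dots,N_s$, and every abelian subvariety is a sum of some of them. The complementary subvariety of $N_j$ with respect to $\theta$ is the sum of the others. Hence the tangent spaces $V_j$ of the $N_j$ form an orthogonal decomposition of $V$. Dually,
\[
H^1(A,\Q)=\bigoplus_jH_j,\qquad \theta=\sum_j\eta_j\quad\text{with }\eta_j\in\w^2H_j .
\]

\begin{Prop}\label{prop:class}
Let $X$ be a component of an effective cycle $Z$ of minimal class. Then $[X]$ is a sum of distinct monomials $\prod_j\eta_j^{b_j}/b_j!$.
\end{Prop}

\begin{proof}
Write $\w^dV=\bigoplus_aE_a$, where $E_a=\bigotimes_j\w^{a_j}V_j$ and $\sum a_j=d$. For $J\subset\{1,\dots,s\}$, put $V_J=\bigoplus_{j\in J}V_j$ and $a(J)=\sum_{j\in J}a_j$. Let $r(J)$ be the dimension of the image of $X$ in $A/\sum_{j\notin J}N_j$. Let $E$ be the sum of those $E_a$ for which $a(J)\le r(J)$ for all $J$.

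The projection of a tangent space of $X$ to $V_J$ has dimension at most $r(J)$. Therefore $U(X)\subset E$.

Let $y$ be a smooth point of another component $Y$ of $Z$, and put
\[
S=\{\langle\,\cdot\,,v\rangle: v\in T_yY\}\subset W.
\]
The line $\w^dS$ is spanned by $\langle\,\cdot\,,\xi_y\rangle$, which vanishes on $X$ by Proposition \ref{prop:projectors}. The $1$-forms pulled back from $A/\sum_{j\notin J}N_j$ are the $\langle\,\cdot\,,v\rangle$ with $v\in V_J$. So Lemma \ref{lem:CdF} gives a set $J$ with $\dim(T_yY\cap V_J)>r(J)$. It follows that $\xi_y$ lies in the sum of the $E_a$ with $a(J)>r(J)$, and is orthogonal to $E$.

Thus $E$ is orthogonal to $U(Y)$ for all $Y\ne X$. Proposition \ref{prop:projectors} gives $E\subset U(X)$, so $C(X)$ is the projector onto $E$. The projector onto $E_a$ is $C\bigl(\prod_j\eta_j^{b_j}/b_j!\bigr)$ with $b_j=\dim N_j-a_j$. Since a class of type $(c,c)$ is determined by its matrix $C$, the claim follows.
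\end{proof}

\section{Splitting the lattice}\label{sec:lattice}

The classes $\eta_j$ are rational, but need not be integral. In this section we show that the integrality of $[X]$ forces the lattice to split, which completes the proof of Theorem \ref{thm:components}.

Let $\BB$ be a family of $c$-element subsets of $\{1,\dots,g\}$. For a symplectic space over any field, with symplectic basis $x_1,y_1,\dots,x_g,y_g$, put
\[
\alpha_\BB=\sum_{I\in\BB}\ \prod_{i\in I}(x_i\wedge y_i).
\]
Write $i\sim l$ if $i=l$ or the transposition $(i\,l)$ preserves $\BB$. This is an equivalence relation. For an equivalence class $J$, the \emph{block} $P_J$ is the span of the $x_i,y_i$ with $i\in J$.

The element $\alpha_\BB$ is a sum of products of divided powers of the bivectors $\sum_{i\in J}x_i\wedge y_i$. It is therefore given by the same formula for any choice of symplectic bases of the blocks.

\begin{Prop}\label{prop:split}
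Let $\Lambda$ be a self-dual lattice in a symplectic $\Q$-vector space as above. If $\alpha_\BB\in\w^{2c}\Lambda$, then $\Lambda=\bigoplus_J(\Lambda\cap P_J)$.
\end{Prop}

We use three facts about a semisimple group $G$ over an algebraically closed field. In the first two, $G$ acts linearly on a vector space containing $v$.
\begin{itemize}
\item[(i)] If the stabilizer of $v$ lies in no proper parabolic subgroup, then the orbit $Gv$ is closed \cite{Kempf}.
\item[(ii)] If $\lambda$ is a cocharacter and $v'=\lim_{t\to0}\lambda(t)v$ exists and lies in $Gv$, then $v'=uv$ for some $u$ in the unipotent radical of the parabolic subgroup attached to $\lambda$ \cite[Theorem 3.3]{BMRT}.
\item[(iii)] A closed, connected, reduced subgroup containing a maximal torus $T$ is generated by $T$ and the root subgroups it contains \cite[13.20]{Borel}.
\end{itemize}

\begin{Lem}\label{lem:GIT}
Work over an algebraically closed field. Let $\lambda$ be a cocharacter of the symplectic group such that $\lim_{t\to0}\lambda(t)\alpha_\BB$ exists. For an integer $w$, let $F$ be the sum of the weight spaces of $\lambda$ of weight at least $w$ in the standard representation. Then $F=\bigoplus_J(F\cap P_J)$.
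\end{Lem}

\begin{proof}
Let $\Gamma$ be the identity component of the reduced stabilizer of $\alpha_\BB$. It contains $\SL_2^g$, acting on the planes $\langle x_i,y_i\rangle$. The subspaces invariant under $\SL_2^g$ are sums of these planes, so no nonzero invariant subspace is isotropic. By (i), the orbit of $\alpha_\BB$ is closed.

By (ii), the limit equals $u\alpha_\BB$ for an element $u$ preserving $F$. The cocharacter $u^{-1}\lambda u$ takes values in $\Gamma$ and defines the same subspace $F$. It remains to show that $\Gamma$ preserves each block.

By (iii), it suffices to treat the root subgroups contained in $\Gamma$. The long ones lie in $\SL_2^g$. A short one is conjugate under $\SL_2^g$ to
\[
x_i\mapsto x_i+tx_l,\qquad y_l\mapsto y_l-ty_i
\]
for some $i\ne l$. Write
\[
\alpha_\BB=\beta_0+x_iy_i\,\beta_i+x_ly_l\,\beta_l+x_iy_ix_ly_l\,\beta_{il},
\]
where the $\beta$'s involve neither index. The substitution changes $\alpha_\BB$ by $t\,x_ly_i(\beta_i-\beta_l)$. The coefficients of $\beta_i$ and $\beta_l$ are $0$ or $1$, so in every characteristic this change vanishes only if $i\sim l$. In that case the root subgroup preserves the blocks.
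\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:split}]
Let $\Lambda_J$ be the projection of $\Lambda$ to $P_J$. It has a basis $x_i',y_i'$, $i\in J$, in which the only nonzero pairings are $\langle x_i',y_i'\rangle=-\langle y_i',x_i'\rangle=q_i\in\Q^*$.

Fix a prime $p$. Choose a finite extension of $\Q_p$ containing square roots $s_i$ of all $q_i$, with ring of integers $\OO$ and uniformizer $\varpi$. We replace the given bases of the blocks by $x_i=x_i'/s_i$ and $y_i=y_i'/s_i$. These span a self-dual $\OO$-lattice $\Lambda_0$, and
\begin{equation}\label{eq:projection}
\Lambda_J\otimes\OO=\bigoplus_{i\in J}s_i(\OO x_i+\OO y_i).
\end{equation}
We claim that $\Lambda\otimes\OO=\Lambda_0$.

By the Cartan decomposition of the symplectic group, $\Lambda_0$ has a symplectic basis $u_{\pm1},\dots,u_{\pm g}$ such that
\[
\Lambda\otimes\OO=\bigoplus_\nu\OO\,\varpi^{-w_\nu}u_\nu,\qquad w_\nu\in\Z,\quad w_{-\nu}=-w_\nu .
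\]
Suppose that $w=\max w_\nu$ is positive. Let $\kappa$ be an algebraic closure of the residue field, and let $\lambda$ be the cocharacter of $\Sp(\Lambda_0\otimes\kappa)$ with weight $w_\nu$ on $u_\nu$.

Since $\alpha_\BB\in\w^{2c}\Lambda$, its coefficient on a monomial in the $u_\nu$ of negative total weight is divisible by $\varpi$. The reduction of $\alpha_\BB$ therefore has a limit under $\lambda$. By Lemma \ref{lem:GIT}, the weight space $F$ of weight $w$ contains its projection to each block.

The space $F$ is nonzero, and it is isotropic because $w>0$. It is spanned by the reduction of $\varpi^w(\Lambda\otimes\OO)\subset\Lambda_0$. By \eqref{eq:projection}, its projection to a block is a sum of planes $\langle x_i,y_i\rangle$, namely those for which $\varpi^ws_i$ is a unit. Such a sum is isotropic only if it is zero. So $F=0$, a contradiction.

Hence $\Lambda\otimes\OO=\Lambda_0$, and the projections to the blocks preserve $\Lambda\otimes\OO$. Since $p$ was arbitrary, they preserve $\Lambda$.
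\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:components}]
Part (a) is contained in Proposition \ref{prop:projectors}.

For (b), the bivector $\theta$ makes $H^1(A,\Q)$ a symplectic space in which $H^1(A,\Z)$ is self-dual. Choose a symplectic basis of each $H_j$. By Proposition \ref{prop:class}, a component $X$ has class $\alpha_\BB$ for a family $\BB$ in which the indices belonging to any one $H_j$ are equivalent. Each block is therefore a sum of some of the $H_j$, and in particular a Hodge substructure.

By Proposition \ref{prop:split}, the blocks define a decomposition of $(A,\theta)$ as a product of principally polarized abelian varieties. The class $[X]$ is a sum of distinct monomials in the divided powers of their polarizations. Expanding these in terms of the indecomposable factors gives the assertion. If $(A,\theta)$ is indecomposable, then $[X]=\theta^c/c!=[Z]$, so $X=Z$.
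\end{proof}

\appendix
\section{A mixed inequality for forms on exterior powers}\label{app}

This appendix contains the linear algebra used for Theorem \ref{thm:multi}. Let $k_1,\dots,k_m$ be positive integers with sum $g$, and put $\mu=g!/\prod k_i!$. Let $v_I$ denote the standard basis vectors of $\w^k\C^g$. The tensor
\[
\eps=\sum\eps(I_1,\dots,I_m)\,v_{I_1}\otimes\dots\otimes v_{I_m}\ \in\ \bigotimes_i\w^{k_i}\C^g
\]
spans a copy of the determinant representation of $\GL_g$, and $\|\eps\|^2=\mu$.

\begin{Prop}\label{prop:mixed}
Let $M_i$ be positive definite Hermitian operators on $\w^{k_i}\C^g$. Then
\[
\bigl\langle(M_1\otimes\dots\otimes M_m)\eps,\eps\bigr\rangle\ \ge\ \mu\prod_i(\det M_i)^{1/\binom g{k_i}}.
\]
If $m\ge3$ and equality holds, there is a positive definite Hermitian operator $G$ on $\C^g$ such that each $M_i$ is a positive multiple of $\w^{k_i}G$.
\end{Prop}

We first determine the infinitesimal stabilizer of $\eps$. An endomorphism $Y_i$ of $\w^{k_i}\C^g$ acts on the tensor product through the $i$-th factor. For $Y\in\End(\C^g)$, let $Y^{(k)}$ be the induced derivation on $\w^k\C^g$.

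\begin{Lem}\label{lem:stabilizer}
Let $m\ge3$. If $(Y_1+\dots+Y_m)\eps=0$, then there is $Y\in\End(\C^g)$ such that each $Y_i-Y^{(k_i)}$ is scalar.
\end{Lem}

\begin{proof}
The solutions $(Y_i)$ form a representation of $\mathrm{PGL}_g$ under conjugation, and those of the stated form make up a subrepresentation. Every nonzero representation of $\mathrm{PGL}_g$ has a nonzero vector of weight zero. It is therefore enough to treat solutions of weight zero.

For such a solution each $Y_i$ is diagonal, say $Y_iv_I=y_i(I)v_I$. The equation says that $\sum_iy_i(I_i)=0$ for every ordered partition $(I_1,\dots,I_m)$ with $|I_i|=k_i$.

Fix two indices $a\ne b$. For a set $I$ of size $k_i-1$ avoiding $a$ and $b$, put
\[
D_i(I)=y_i(I\cup\{a\})-y_i(I\cup\{b\}).
\]
Exchanging $a$ and $b$ in a partition shows that $D_i(I)=D_l(I')$ whenever $i\ne l$ and $I\cap I'=\emptyset$.

Since $m\ge3$, we have $k_i+k_l\le g-1$. So two sets $I$ that differ by exchanging one element are disjoint from a common set $I'$. Consequently $D_i(I)$ is a constant $t_{ab}$, independent of $i$ and $I$.

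Using a set $I$ that avoids three given indices, we get $t_{ab}+t_{bb'}=t_{ab'}$. Hence $t_{ab}=t_a-t_b$ for suitable numbers $t_a$. Then $y_i(I)-\sum_{a\in I}t_a$ is independent of $I$, and we take $Y=\mathrm{diag}(t_a)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mixed}]
By homogeneity we may assume that $\det M_i=1$. Write $M_i=e^{Y_i}$ with $Y_i$ Hermitian and traceless, and put $T=\sum Y_i$. Then $\bigotimes M_i=e^T$.

Each part of an ordered partition is determined by the other parts, and every subset of size $k_i$ occurs equally often as the $i$-th part. Therefore
\[
\langle Y_i\eps,\eps\rangle=\frac{\mu}{\binom g{k_i}}\tr Y_i=0.
\]
The operator $e^T-1-T$ is semipositive, and its kernel is $\ker T$. So $\langle e^T\eps,\eps\rangle\ge\mu$, with equality if and only if $T\eps=0$.

In the case of equality with $m\ge3$, Lemma \ref{lem:stabilizer} gives $Y_i=Y^{(k_i)}+\lambda_i$. Taking Hermitian parts, we may assume that $Y$ is Hermitian and the $\lambda_i$ are real. Then $M_i=e^{\lambda_i}\w^{k_i}e^Y$.
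\end{proof}

\end{document}
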